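\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand\bQ{\mathbb{Q}}
\newcommand\bF{\mathbb{F}}
\newcommand\bC{\mathbb{C}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\End{End}
\newcommand\case[1]{\textup{(}\textit{#1\/}\textup{)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}
\newtheorem{ex}[theorem]{Example}

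\title[A Lang--Weil bound for finite subgroups]{On the number of points of a finite subgroup lying on a subvariety of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian varieties, Torsion points, Theta divisors, Finite fields}
\subjclass{14K12, 14G15, 14G17, 14H40}

\begin{document}

\begin{abstract}
We show that the Lang--Weil upper bound extends to arbitrary finite subgroups of abelian varieties. Let $V$ be a subvariety of dimension $d$ that has trivial stabilizer and stays irreducible when pulled back by isogenies. If a finite subgroup has at most $\lambda^{\dim B}$ points on every abelian subvariety $B$, then it has at most $\lambda^d+C\lambda^{d-1/2}$ points on $V$, with $C$ independent of the characteristic. In particular $V$ contains at most $N^{2d}+CN^{2d-1}$ points of order dividing $N$, and both terms are sharp. We also prove that a subgroup attaining a fixed proportion of the bound is, up to bounded index, the group of fixed points of a generalized Frobenius endomorphism.
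\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq 2$ over an algebraically closed field $k$ of characteristic $p\geq 0$. Degrees are measured with a very ample line bundle $L$. Subvarieties are closed and integral, and $\sharp$ counts $k$-points. Let $G\subseteq A(k)$ be a finite subgroup and let $\lambda\geq 1$ be real. We say that $G$ has \emph{width at most $\lambda$} if
\[
\sharp\,(G\cap B)\leq \lambda^{\dim B}\quad\text{for every abelian subvariety $B\subseteq A$.}
\]
The group $A[N]$ of points of order dividing $N$ has width at most $N^2$. If $A$ is simple, any $G$ has width at most $(\sharp\,G)^{1/g}$. Standard zero estimates give a first bound, which is proved in the Appendix.

\begin{prop}\label{prop:weak}
If $G$ has width at most $\lambda$, then $\sharp\,(V\cap G)\leq g^d\deg(V)\,\lambda^d$ for every subvariety $V\subseteq A$ of dimension $d$.
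\end{prop}

For a curve $X$ of genus $g$ in its jacobian $J$, intersection theory bounds $\sharp\,(X\cap J[N])$ by about $gN^2$. Boxall \cite{Bo20} used Cantor's division polynomials to remove the factor $g$ when $X$ is hyperelliptic, the base point is a Weierstrass point, and $p=0$ or $p>N$. In \cite{Bo22} he extended the method to other curves. It rests on the non-vanishing of a determinant, which can fail in small characteristic, and \cite{Bo20} leaves open how to improve the general bound when $2\leq p\leq N$. The curves with many torsion points found there all satisfy $J[N]=J(\bF_q)$ for some $q$.

Our purpose is to show that both features, the leading coefficient $1$ and the role of finite fields, persist in every characteristic, in every dimension and for every finite subgroup.

Call a subvariety $V\subseteq A$ \emph{primitive} if no non-zero $a\in A(k)$ satisfies $V+a=V$, and if $[m]^{-1}V$ is irreducible for all $m\geq 1$. Then $0<\dim V<g$, the inverse image of $V$ by any isogeny is irreducible, and $V$ \emph{generates} $A$, meaning that it lies in no coset of a proper abelian subvariety. A curve in its jacobian is primitive. So are the loci $W_d$ for $0<d<g$, and all irreducible theta divisors (Example~\ref{ex:prim}).

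In the next three statements, $V$ is primitive of dimension $d$, and $A$ and $V$ have degree at most $D$.

\begin{theorem}\label{th:bound}
There is a constant $C$, depending only on $g$ and $D$, such that every finite subgroup $G$ of width at most $\lambda$ satisfies
\[
\sharp\,(V\cap G)\leq \lambda^d+C\lambda^{d-1/2}.
\]
In particular, $\sharp\,(V\cap A[N])\leq N^{2d}+CN^{2d-1}$ for all $N$ and all $p$.
\end{theorem}

This is the upper bound that the Lang--Weil theorem would give if $G$ were the group of points of $A$ over a field with $\lambda$ elements. We deduce it by showing that nothing else comes close. For an endomorphism $\Phi$ of $A$, write $A^\Phi$ for its group of fixed points.

\begin{theorem}\label{th:structure}
For each $\ve>0$ there is a constant $C=C(g,D,\ve)$ with the following property. Suppose that $G$ has width at most $\lambda$, that $\lambda>C$ and that $\sharp\,(V\cap G)\geq \ve\lambda^d$. Then $p>0$ and, after $V$ has been translated by an element of $G$, there is a purely inseparable isogeny $\Phi:A\to A$ with zero differential such that $\Phi(V)=V$ and the following hold.

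\case{a} $A$ is isogenous to a product of abelian varieties defined over finite fields, in such a way that a power of $\Phi$ corresponds to the product of their Frobenius endomorphisms. Every eigenvalue $\omega$ of $\Phi$ satisfies $C^{-1}\lambda\leq|\omega|^2\leq C\lambda$.

\case{b} The group $G_0=G\cap A^\Phi$ has index at most $C$ both in $G$ and in $A^\Phi$.

\case{c} We have
\[
\Big|\,\sharp\,(V\cap G)-\frac{\deg(\Phi|_V)}{[A^\Phi:G_0]}\,\Big|\leq C\lambda^{d-1/2}.
\]
\end{theorem}

For points of given order, the extremal cases can be identified and an exact inequality results.

\begin{theorem}\label{th:torsion}
Let $2^{-1/g}<\kappa<1$. There exists $N_0=N_0(g,D,\kappa)$ such that the following hold for $N\geq N_0$.

\case{a} Suppose that $\sharp\,(V\cap A[N])\geq\kappa N^{2d}$. Then there are an integer $t$ with $|t|\leq 2$ and an automorphism $u$ of $A$ with $u^2-tu+1=0$, such that $1-Nu$ is purely inseparable and maps $V$ onto itself. Moreover, $N^2-tN+1$ is a power of $p$.

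\case{b} If $V$ is smooth, with Betti numbers $b_i(V)$, then
\[
\sharp\,(V\cap A[N])\leq\sum_{i=0}^{2d}b_i(V)\,(N-1)^i.
\]
\end{theorem}

We shall see in \S~\ref{sec:examples} that equality can hold in \case{b}, and that neither half of the definition of primitivity can be dropped.

\begin{rems}
\case{a} For a complex theta divisor $\Theta$, Pareschi \cite{Par21} proved the bound $\sharp\,(\Theta\cap A[N])\leq N^{2g}-(N^2-1)^g$ conjectured in \cite{APSM}. It is asymptotic to $gN^{2g-2}$ and is attained on products of elliptic curves. For irreducible $\Theta$, Theorem~\ref{th:bound} gives $N^{2g-2}+O_g(N^{2g-3})$ over any field.

\case{b} Larsen and Pink \cite{LP11} bounded the intersection of a sufficiently general finite subgroup $G$ of a simple algebraic group with a subvariety, by an unspecified constant times the expected power of $\sharp\,G$. Hrushovski \cite{Hr13} studied such inequalities in general, and raised the question of whether extremal configurations in positive characteristic are explained by finite fields. For subgroups of abelian varieties and primitive subvarieties, Theorem~\ref{th:bound} determines the constant and Theorem~\ref{th:structure} produces the fields.

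\case{c} When $p=0$, the uniform Manin--Mumford theorem \cite{Ku21,GGK} is much stronger than our bounds. It fails over $\overline{\bF}_p$, where every point is torsion.

\case{d} Our proof uses compactness and gives no value for $C$ or $N_0$. It therefore does not replace the explicit bounds of \cite{Bo20} for small $N$.
\end{rems}

The proof runs as follows. Consider the hypersurfaces of $V\times A$ that contain all the points $(x,x+\gamma)$ with $\gamma\in G$, and whose degree is bounded in the first variable and $O(\lambda)$ in the second. In \S~\ref{sec:stepanov} we show that if they cut out a set of dimension greater than $2d$, then $\sharp\,(V\cap G)=o(\lambda^d)$. This is a form of Stepanov's method. Its forerunners are the bounds for curves in tori of Garc\'\i a--Voloch \cite{GV88} and Corvaja--Zannier \cite{CZ13}; see also Dolce--Zucconi \cite{DZ26} for curves in complex abelian varieties. In the remaining case, we construct in \S~\ref{sec:quotient} a polarization of bounded degree on $A/G$. In \S~\ref{sec:frob} we show that a bounded multiple of $A\to A/G$ has the form $\alpha+\beta F$, where $F$ is a power of Frobenius and $\alpha$, $\beta$ have bounded degree. The use of jets to prove that a family consists of translates goes back to work on the Mordell--Lang problem over function fields, such as \cite{Bu92,PZ03}. The points are counted in \S~\ref{sec:count}. As in \cite{Bo20}, Hasse--Schmidt derivatives allow all characteristics to be treated together.

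\subsection{Notation and conventions}\label{sub:conv}
If one of Theorems~\ref{th:structure} and~\ref{th:torsion} were false, there would be a sequence of counterexamples with larger and larger constants. So in \S\S~\ref{sec:prelim}--\ref{sec:count} we consider a sequence of data $(k,A,L,V,G,\lambda)$ as above, with the same $g$, $d$, $D$, $\ve$, such that
\begin{equation}\label{eq:many}
\lambda\to\infty\qquad\text{and}\qquad\sharp\,(V\cap G)\geq\ve\lambda^d.
\end{equation}
We choose a non-principal ultrafilter and suppress the index. Each assertion is meant to hold for a set of indices in the ultrafilter. Extending the fields $k$, we suppose them uncountable.

A number is \emph{fixed} if it does not depend on the index. The constants implied by $\ll$, $\asymp$ and $O$ are fixed. For divisor classes, $M\ll M'$ means that $cM'-M$ is nef for a fixed $c$. A projective variety is \emph{bounded} if its degree and the dimension of its ambient space are $\ll 1$. A morphism is bounded if its graph is. Bounded objects correspond to objects over the ultraproduct $K$ of the fields $k$. The correspondence preserves dimension, irreducibility, reducedness and all other constructible properties (see \cite{DS84}). Hence any construction carried out over $K$ yields bounded objects.

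If $q$ is a power of $p$, then $F_q:A\to A^{(q)}$ is the relative Frobenius morphism. Note that $A^{(q)}$ and $V^{(q)}$ are bounded whatever $q$ is, and that $F_q^*L^{(q)}=L^q$.

\section{Degrees and derivatives}\label{sec:prelim}

Put $\Lambda=\lceil\lambda\rceil$ and $H=L\boxtimes L^{\Lambda}$, a line bundle on $A\times A$. The group $G$ acts on $A\times A$ by translation on the second factor. The first lemma is proved in the Appendix.

\begin{lemma}\label{lem:sesh}
\case{a} The bound of Proposition~\ref{prop:weak} also holds for $G^r\subseteq A^r$, with the line bundle $L^{\boxtimes r}$.

\case{b} The $G$-orbit of any subvariety of $A\times A$ has $H$-degree $\gg\sharp\,G$.

\case{c} If $b>g\lambda(r+g+1)$, the sections of $L^b$ realize arbitrary $r$-jets simultaneously at all points of any given coset of $G$.
\end{lemma}

\begin{lemma}\label{lem:size}
We have $\sharp\,G\asymp\lambda^g$.
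\end{lemma}

\begin{proof}
Since $V$ generates $A$, the sum $V^g\to A$ is surjective. Outside a bounded proper closed subset of $V^g$, its fibres have dimension $gd-g$ and bounded degree. By Lemma~\ref{lem:sesh}~\case{a}, $\ve^g\lambda^{gd}\ll\lambda^{gd-1}+\sharp\,G\cdot\lambda^{gd-g}$. This gives the lower bound, and the upper bound is a hypothesis.
\end{proof}

The next lemma adds the action of $G$ to an argument of Ein and Lazarsfeld \cite{EL99}.

\begin{lemma}\label{lem:EL}
Let $T\subseteq A$ be a bounded subvariety, possibly a point, and fix $n$. Let $\cJ$ be a $G$-stable ideal sheaf on $T\times A$, generated by sections of line bundles numerically equivalent to $H^n$.

\case{a} The components of the zero set of $\cJ$ have total $H$-degree $\ll\lambda^g$, and they form a bounded number of $G$-orbits.

\case{b} There is a fixed $r$ such that, along any formal arc, the order of $\cJ$ is at most $r$ times that of $\sqrt{\cJ}$.
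\end{lemma}

\begin{proof}
We may suppose $\cJ\neq0$. On the normalized blow-up of $\cJ$, let $E=\sum r_jE_j$ be the exceptional divisor and $M$ the pull-back of $nH$. Let $Z_j\subseteq T\times A$ be the image of $E_j$, and put $s=\dim(T\times A)$. Both $M$ and $M-E$ are nef, and $-E$ is relatively ample. Therefore
\[
\lambda^g\gg M^s\geq M^s-(M-E)^s=\sum_{i=0}^{s-1}E\cdot M^i\cdot(M-E)^{s-1-i}\geq\sum_jr_j\deg_HZ_j,
\]
where for each $E_j$ we have kept the term $i=\dim Z_j$. By Lemmas~\ref{lem:sesh} and~\ref{lem:size}, the orbit of each $Z_j$ has degree $\gg\lambda^g$. So the number of orbits and $r=\max r_j$ are bounded. The components of the zero set are among the $Z_j$, whence \case{a}. The pull-back of $\sqrt{\cJ}^{\,r}$ lies in $\cO(-E)$, and \case{b} follows on lifting the arc.
\end{proof}

Choose a bounded smooth affine open set $U\subseteq V$, with \'etale coordinates $z=(z_1,\dots,z_d)$ and a nowhere vanishing section $\theta_0$ of $L$. We take $U$ to be the complement of a hypersurface section. For a rational function $\varphi$ on $U\times A$, define $\cD_\nu\varphi$ by the expansion
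\[
\varphi(x',\,y+x'-x)=\sum_{\nu}(\cD_\nu\varphi)(x,y)\,\big(z(x')-z(x)\big)^\nu.
\]

\begin{lemma}\label{lem:der}
Fix $a$ and $t$. There are a fixed $a'$ and a section $h$ of $L^{a'}|_V$, invertible on $U$, with the following property. Let $b\geq1$ and $P\in\Pic^0(A)$. Let $s$ be a section of $L^a\boxtimes(L^b\otimes P)$ on $V\times A$, and let $\theta$, $\theta'$ be non-zero sections of $L$, $L\otimes P$. Put $\varphi=s/\big(\theta_0(x)^a\theta(y)^{b-1}\theta'(y)\big)$. Then for $|\nu|\leq t$,
\[
h(x)\,\theta(y)^{b-1+t}\,\theta'(y)^{1+t}\,\cD_\nu\varphi
\]
is a section of $L^{a'}\boxtimes(L^{b+2t}\otimes P^{t+1})$ on all of $V\times A$.
\end{lemma}

\begin{proof}
Write $\varphi=\sum u_j(x)v_j(y)$, where the $u_j\theta_0^a$ form a basis of $H^0(V,L^a)$. In formal coordinates $w$ at the origin, $v_j(y+w)=\sum_\mu\partial_\mu v_j(y)\,w^\mu$. The operator $\partial_\mu$ is regular on $A$ and raises pole orders by at most $|\mu|$. Hence $\cD_\nu\varphi$ is a combination of the $\partial_\mu v_j$ with $|\mu|\leq t$. Its coefficients come from the Taylor expansions of $u_j(x')$ and of $w=x'-x$. They form a bounded list of regular functions on $U$, independent of $b$ and $s$. Take for $h$ a common denominator.
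\end{proof}

\section{The auxiliary function}\label{sec:stepanov}

Let $\Delta=\{(x,x)\mid x\in V\}\subseteq V\times A$. Let $\cS_n$ be the set of all sections on $V\times A$ of the bundles $L^n\boxtimes(L^{n\Lambda}\otimes P)$, $P\in\Pic^0(A)$, that vanish on $\Delta+G$. Let $\cZ_n$ be their common zero set. The sets $\cZ_n$ are $G$-stable and decrease with $n$.

For fixed $n$, consider the components of $\cZ_n$ that contain $\Delta$. Their largest dimension is non-increasing in $n$, so it is eventually equal to some $d+e$. By Lemma~\ref{lem:EL}, the components of this dimension lie in boundedly many orbits, and this set of orbits also stabilizes, say from $n_0$ on. Choose one such component $\cW_0$ of $\cZ_{n_0}$ and put $\cW=\cW_0+G$. Then
\begin{equation}\label{eq:W}
\text{for every fixed $n$, all members of $\cS_n$ vanish on $\cW$.}
\end{equation}
The same applies to sections of smaller bidegree, since $L$ has no base points.

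\begin{prop}\label{prop:step}
We have $e\leq d$.
\end{prop}

\begin{proof}
Suppose $e\geq d+1$. Fix a large integer $M$. Then fix $r\geq g+2$ so large that, with $\tau=Mr$ and $t=d\tau+1$, we have $\binom{r+e}{e}>t^d+1$. Put $b=2gr\Lambda$.

Let $\cI$ be the ideal of the diagonal in $V\times V$. We look for a section $s$ of $L^a\boxtimes L^b$ on $V\times A$ such that
\begin{equation}\label{eq:cond}
s(x,\,\gamma+x-x')\equiv0\pmod{\cI^t}\qquad\text{for all $\gamma\in G$.}
\end{equation}
For each $\gamma$, the left-hand side modulo $\cI^t$ is a section of a sheaf filtered by the $L^a\otimes\cI^j/\cI^{j+1}$ with $j<t$. Their ranks add up to at most $t^d$. So for a fixed large $a$, \eqref{eq:cond} imposes at most $\sharp\,G\cdot(t^d+1)\,h^0(V,L^a)$ linear conditions.

On the other hand, the generic fibre of $\cW\to V$ is $G$-stable of dimension $e$. By Lemma~\ref{lem:sesh}~\case{c}, applied over $\overline{k(V)}$, the sections of $L^b$ restrict to a space of dimension at least $\sharp\,G\cdot\binom{r+e}{e}$ on this fibre. Hence the sections of $L^a\boxtimes L^b$ restrict to a space of dimension at least $\sharp\,G\cdot\binom{r+e}{e}\,h^0(V,L^a)$ on $\cW$. It follows that some solution $s$ of \eqref{eq:cond} does not vanish on $\cW$.

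By \eqref{eq:W}, there exists $\gamma_0\in G$ such that $f(x)=s(x,x+\gamma_0)$ is not identically zero. Let $\xi\in U\cap G$. Putting $x'=\xi$ and $\gamma=\gamma_0+\xi$ in \eqref{eq:cond}, we see that $f$ vanishes to order at least $t$ at $\xi$.

For $0\leq j\leq d$, let $Z_j\subseteq U$ be the set where $f$ has order greater than $j\tau$. Apply Lemma~\ref{lem:der} with $\theta=\theta'$ non-zero at every point of $G$, restrict to $y=x+\gamma_0$, and discard the zeros of $\theta(x+\gamma_0)$. Then $Z_j$ is cut out by the Hasse--Schmidt derivatives of order at most $j\tau$. These are sections of a single line bundle numerically equivalent to $L^n$, where $n=a'+b+2t\leq3gr\lambda$.

We have $U\cap G\subseteq Z_d\subseteq\dots\subseteq Z_0$ and $\dim Z_0<d$. So each point of $U\cap G$ lies on a component $Y$ of some $Z_j$, $j<d$, that is contained in $Z_{j+1}$. The equations of $Z_j$ vanish to order at least $\tau$ along $Y$. For given $j$ and given codimension $c\geq 1$, B\'ezout's inequality for $c$ general linear combinations of these equations gives $\tau^c\sum_Y\deg Y\leq n^cD$. Apply Proposition~\ref{prop:weak} to the closures of the $Y$ and to $V-U$. We obtain
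\[
\sharp\,(V\cap G)\leq dD\sum_{c=1}^d\Big(\frac{3g\lambda}{M}\Big)^c(g\lambda)^{d-c}+O(\lambda^{d-1}).
\]
For $M$ large in terms of $g$, $D$ and $\ve$, this contradicts \eqref{eq:many}.
\end{proof}

\section{A polarization of the quotient}\label{sec:quotient}

In general $A/G$ has no polarization of small degree. We now use $\cW$ to construct one. The subvariety $B$ below will turn out to be zero.

\begin{prop}\label{prop:quot}
There is a bounded abelian subvariety $B\neq A$ with the following properties. Let $\bar L$ be a bounded very ample bundle on $\bar A=A/B$, and let $\pi:A\to A'=A/(B+G)$ be the quotient map.

\case{a} $A'$ has a very ample line bundle $L'$ of bounded degree, whose pull-back to $\bar A$ is $\asymp\lambda\bar L$.

\case{b} The graph of $\pi|_V$ lies in a bounded subvariety of $V\times A'$ of dimension at most $2d-\dim B$.
\end{prop}

\begin{proof}
Choose a very general point $x\in U$ and a component $W\subseteq A$ of the fibre of $\cW_0$ at $x$. It has dimension $e$ and is a component of the fibre of $\cZ_{n_0}$. Let $B$ be the largest abelian subvariety stabilizing $W$. Then $\dim B\leq e<g$. Since $A$ has only countably many abelian subvarieties, $\cW_0$ is $B$-stable.

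Choose a bounded irreducible curve $X\subseteq V$ through $x$ that generates $A$. For instance, cut $V$ by $d-1$ general cubics through $x$ and a second very general point. Let $\cJ$ be the ideal on $X\times A$ generated by the sections
\[
(x',a)\longmapsto s(x',y+a),\qquad s\in\cS_{n_0},\ y\in W.
\]
Lemma~\ref{lem:EL} applies to $\cJ$. Its zero set $\cT$ consists of the pairs $(x',a)$ such that $W+a$ lies in the fibre of $\cZ_{n_0}$ at $x'$. It is $B$-stable, and $B$ is the only component through the origin of its fibre at $x$.

\emph{Step 1: $B$ is bounded.} Lemma~\ref{lem:EL} with $T=\{x\}$ gives
\[
\lambda^{\dim B}\deg(B)\,[G:G\cap B]\ll\lambda^g.
\]
As $\sharp\,G\asymp\lambda^g$ and $\sharp\,(G\cap B)\leq\lambda^{\dim B}$, we get $\deg B\ll1$ and $\sharp\,(G\cap B)\asymp\lambda^{\dim B}$. Thus the image $\bar G$ of $G$ in $\bar A$ has order $\asymp\lambda^{g'}$, where $g'=g-\dim B$. Let $\ell$ be the ample rational class on $A'$ that pulls back to $\Lambda\bar L$. Then $\ell^{g'}\asymp1$.

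Let $Z$ be a $(B+G)$-stable closed subset of $A\times A$ of pure dimension, and let $Z'$ be its image in $A\times A'$. The pull-back of $\bar L$ to $A$ is $\ll L$, so the projection formula gives
\begin{equation}\label{eq:deg}
\lambda^g\deg_{L\boxtimes\ell}Z'\asymp\sharp\,\bar G\cdot\Lambda^{\dim B}\deg(B)\deg_{L\boxtimes\ell}Z'\ll\deg_HZ.
\end{equation}

\emph{Step 2: curves of bounded degree generate $A'$.} Each component of $\cT$ through $(x,0)$ is $B$-stable, of dimension at most $\dim B+1$. Its image in $A'$ is therefore the origin or a curve through the origin. By Lemma~\ref{lem:EL} and \eqref{eq:deg}, these curves have $\ell$-degree $\ll1$.

Let $A_1'$ be the abelian subvariety they generate, of dimension $g_1$. It is a sum $X_1+\dots+X_{g_1}$ of such curves, with repetitions allowed. The pull-back of $\ell$ by the sum map is at most $g_1$ times the sum of its pull-backs from the factors, so $\ell^{g_1}\cdot A_1'\ll1$. Let $A_1\supseteq B$ be the corresponding abelian subvariety of $A$. Then
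\[
\ell^{g_1}\cdot A_1'=\Lambda^{g_1}\deg(A_1/B)\,\frac{\sharp\,(G\cap B)}{\sharp\,(G\cap A_1)}\gg\deg(A_1/B).
\]
Hence $A_1$ is bounded.

Let $x'$ run along a branch of $X$ at $x$, and consider the arc $(x',x'-x)$ through $(x,0)$. Fix $t$. For $s\in\cS_{n_0}$ and $y\in W$, apply Lemma~\ref{lem:der} with general $\theta$ and $\theta'$. The resulting sections vanish on $\Delta+G$, because $s(x',x'+\gamma)=0$. By \eqref{eq:W} they vanish at $(x,y)$. This means that $s(x',y+x'-x)$ vanishes to order greater than $t$ at $x'=x$. So $\cJ$ has order greater than $t$ along the arc.

Near $(x,0)$ we have $\cT\subseteq X\times A_1$. By Lemma~\ref{lem:EL}~\case{b}, the curve $X-x$ has contact of order at least $t/r$ with $A_1$. Both are bounded and $t$ is arbitrary, so B\'ezout's theorem forces $X-x\subseteq A_1$. Therefore $A_1=A$ and $A_1'=A'$.

\emph{Step 3.} The product of the jacobians of the normalizations of the $X_j$ maps onto $A'$. Composing this map with its dual gives a polarization $\mu:\widehat{A'}\to A'$. Let $\phi_\ell:A'\to\widehat{A'}$ be the quasi-isogeny attached to $\ell$. The eigenvalues of $\mu\phi_\ell$ are real and positive. By Matsusaka's trace formula \cite{Ma59}, their sum is $2\sum_j\ell\cdot X_j\ll1$. Their product is $\deg(\mu)\,(\ell^{g'}/g'!)^2\asymp\deg\mu\geq1$. So all of them are $\asymp1$, and $\deg\mu\ll1$. Thus $6\deg(\mu)\,\mu^{-1}$ comes from a very ample line bundle $L'\asymp\ell$, which proves \case{a}. For \case{b}, take the image of $\cW$ and use \eqref{eq:deg} and Proposition~\ref{prop:step}.
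\end{proof}

\section{The appearance of Frobenius}\label{sec:frob}

Let $A'$ be any bounded abelian variety and $\psi:A\to A'$ a homomorphism, not necessarily bounded. Its jets of each fixed order at the origin have a limit over $K$. These limits define a homomorphism $\hat\psi$ of formal groups over $K$. Call $\psi$ \emph{expanding} if $m\psi-\alpha$ is surjective for every fixed $m\geq1$ and every bounded homomorphism $\alpha$.

Let $\cY\subseteq V\times A'$ be the smallest bounded closed set containing the graph of $\psi|_V$. Over $K$, it is the Zariski closure of the set of points $(x,\psi(x))$, $x\in V(K)$. It is irreducible, because the graphs are. The following lemma uses only that $V$ is bounded and primitive.

\begin{lemma}\label{lem:rigid}
Suppose that $\psi$ is expanding and that $\dim\cY\leq2d-(g-\dim A')$. Then $\dim A'=g$ and $\dim\cY=2d$. Moreover, there are a fixed $m\geq1$ and a bounded homomorphism $\alpha:A\to A'$ such that $\hat\alpha=m\hat\psi$, and such that the image of $\cY$ under $(x,y)\mapsto my-\alpha(x)$ has dimension $d$.
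\end{lemma}

\begin{proof}
Work over $K$, and shrink $U$ so that $\cY$ is flat over it. Let $\Delta_t$ be the $t$-th infinitesimal neighbourhood of the diagonal in $U\times U$. Consider
\[
\cY\times_V\Delta_t\longrightarrow V\times A',\qquad\big((x,y),(x,x')\big)\longmapsto\big(x',\,y+\hat\psi(x'-x)\big).
\]
The source is finite and flat over the integral scheme $\cY|_U$. Its fibres over the dense set of points $(x,\psi(x))$ are mapped into $\cY$. Hence the whole source is. Write $Y_x$ for the scheme-theoretic fibres of $\cY$. By flatness,
\begin{equation}\label{eq:flow}
Y_{x'}=Y_x+\hat\psi(x'-x)
\end{equation}
over the formal neighbourhood of every $x\in U(K)$.

Choose $x_0\in U(K)$. Let $S$ be the stabilizer group scheme of $Y_{x_0}$, and $\rho:A'\to A'/S$ the quotient map. The orbit of $Y_{x_0}$ is a closed subscheme of the Hilbert scheme, isomorphic to $A'/S$. By \eqref{eq:flow}, the map $x\mapsto Y_x$ factors through it formally at $x_0$, and hence on all of $U$. We obtain $\xi:U\to A'/S$ with $Y_x=Y_{x_0}+\xi(x)$. Near every $x$ we have formally $\xi(x')-\xi(x)=\rho\hat\psi(x'-x)$.

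Let $\cB\subseteq A\times A'/S$ be the abelian subvariety generated by the points $(x-x_0,\xi(x))$. For large $r$ the sum map $U^r\to\cB$ is dominant, so it is flat at some point. Completing at that point shows that the formal group of $\cB$ lies in the graph of $\rho\hat\psi$. So $\dim\cB\leq g$. Since $V$ generates $A$, the projection $\cB\to A$ is an isogeny. Hence there are $m_0\geq1$ and $\alpha_0:A\to A'/S$ with
\[
m_0\,\xi(x)=\alpha_0(x-x_0),\qquad\hat\alpha_0=m_0\rho\hat\psi.
\]
It follows that $(x,y)\mapsto m_0\rho(y)-\alpha_0(x)$ maps $\cY$ onto a translate of $m_0\rho(Y_{x_0})$. This has dimension $\dim\cY-d-\dim S$.

Now return to the fields $k$, and put $\chi=m_0\rho\psi-\alpha_0$. Choose a bounded $\sigma:A'/S\to A'$ with $\rho\sigma=[n]$, $n\geq 1$. Then $n\chi=\rho\circ(nm_0\psi-\sigma\alpha_0)$, so $\chi$ is surjective. Consequently
\[
\dim\chi(V)\leq\dim\cY-d-\dim S\leq d-(g-\dim A')-\dim S=d-\dim\ker\chi.
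\]
So $V$ is stable under the identity component of $\ker\chi$, and therefore $\ker\chi$ is finite. Thus $\dim A'=g$, the group $S$ is finite, and the inequalities are equalities. Take $m=nm_0$ and $\alpha=\sigma\alpha_0$.
\end{proof}

\begin{prop}\label{prop:frob}
In Proposition~\ref{prop:quot} we have $B=0$. Furthermore $p>0$, and there are a fixed $m\geq1$, a power $q\asymp\lambda$ of $p$, and bounded isogenies $\alpha:A\to A'$ and $\beta:A^{(q)}\to A'$ such that
\[
m\pi=\alpha+\beta F_q.
\]
\end{prop}

\begin{proof}
On a bounded abelian subvariety complementary to $B$ we have $\pi^*L'\gg\lambda L$, whereas $\alpha^*L'\ll L$ for every bounded $\alpha$. So $m\pi-\alpha$ contracts no curve of that subvariety, and $\pi$ is expanding. Lemma~\ref{lem:rigid} shows that $B=0$. It also gives $m$ and $\alpha$ such that $V'=(m\pi-\alpha)(V)$ is bounded.

Write $m\pi-\alpha=\beta F_q$, where $\beta$ has non-zero differential and $q=1$ if $p=0$. Since $(m\pi-\alpha)^*L'\asymp\lambda L$, we have
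\[
\beta^*L'\asymp(\lambda/q)\,L^{(q)}.
\]
In particular $q\ll\lambda$.

Suppose that $\lambda/q$ is unbounded. Then $\beta$ is expanding, and its graph over $V^{(q)}$ lies in $V^{(q)}\times V'$. Apply Lemma~\ref{lem:rigid} to $\beta$ and $V^{(q)}$. The set $\cY$ is the whole product, and we obtain $m'$, $\alpha'$ such that $m'V'-\alpha'(V^{(q)})$ has dimension $d$. Now $m'V'$ is the image of $V$ by an isogeny, so it has finite stabilizer. Hence $\alpha'(V^{(q)})$ is a point, and $\alpha'=0$. Then $m'\hat\beta=0$, so $\hat\beta=0$. This contradicts the choice of $\beta$.

Thus $q\asymp\lambda$, $p>0$ and $\beta$ is bounded. Finally, suppose $\alpha$ vanished on a non-zero abelian subvariety. On it we would have $m\pi=\beta F_q$. The left-hand side has bounded inseparable degree, since $\pi$ is \'etale, and the right-hand side does not. So $\alpha$ is an isogeny.
\end{proof}

\section{Proofs of the theorems}\label{sec:count}

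We use two known results. The first is Hrushovski's twisted Lang--Weil estimate (\cite{Hr04}, Theorem~1.1; see also \cite{SV22}).

\begin{theorem}\label{th:HLW}
Let $Y$ be a projective variety of dimension $d$ over $k$, and let $\Gamma\subseteq Y\times Y^{(q)}$ be a subvariety whose projections are finite and surjective. Let $a$ be the degree of the first projection divided by the inseparable degree of the second. Then, for large $q$, the number of $y\in Y$ with $(y,F_qy)\in\Gamma$ is $aq^d+O(q^{d-1/2})$. The constants depend only on the degrees of $Y$ and $\Gamma$ and on the dimension of the ambient space.
\end{theorem}

The second is a special case of a theorem of Pink and R\"ossler (\cite{PR04}, Theorem~3.1).

\begin{theorem}\label{th:PR}
Let $\Phi:A\to A$ be an isogeny mapping onto itself a subvariety that generates $A$ and has finite stabilizer. Then $A$ is isogenous to a product, on each factor of which some power of $\Phi$ acts either as the identity or as the Frobenius endomorphism of a model over a finite field.
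\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
By \S~\ref{sub:conv}, it suffices to obtain the conclusions along our sequence with a fixed $C$. Let
\[
\cH=\{(x,y)\in A\times A^{(q)}\mid\alpha(x)+\beta(y)=0\}.
\]
This is a bounded group. Let $\cB$ be its reduced identity component. The projections $\pi_1:\cB\to A$ and $\pi_2:\cB\to A^{(q)}$ are isogenies. By Proposition~\ref{prop:frob},
\begin{equation}\label{eq:H}
(x,F_qx)\in\cH\iff mx\in G.
\end{equation}

The set $\cH\cap(V\times V^{(q)})$ is bounded and has dimension at most $d$. By Proposition~\ref{prop:weak}, its components of dimension less than $d$ contain $(x,F_qx)$ for only $O(\lambda^{d-1})$ points $x\in G$. So some component $\Gamma$ of dimension $d$ contains such a point. After translating $V$ by an element of $G$, we may suppose that $\Gamma\subseteq\cB$. Since $V$ is primitive,
\[
\pi_1^{-1}(V)=\Gamma=\pi_2^{-1}(V^{(q)}).
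\]
If $(0,y)\in\cB$, then $y$ stabilizes $V^{(q)}$, so $y=0$. Hence $\pi_1$ is bijective, and similarly so is $\pi_2$. Any other component of dimension $d$ would lie in a coset $\cB+(c,0)$ with $c\neq0$, and would give $V+c=V$. So there is none.

Put $\Phi=\pi_1\pi_2^{-1}F_q$. Since $\pi_2$ is purely inseparable of bounded degree and $q\to\infty$, this is a purely inseparable isogeny with zero differential. It maps $V$ onto $V$, and $\Phi^*L\asymp\lambda L$. On any $\Phi$-stable abelian subvariety of dimension $h$, its degree is therefore $\asymp\lambda^h$. Now \case{a} follows from Theorem~\ref{th:PR} and Weil's theorem on the eigenvalues of Frobenius.

We have $x\in A^\Phi$ if and only if $(x,F_qx)\in\cB$. By \eqref{eq:H}, $mA^\Phi\subseteq G_0$ and $[G:G_0]\leq[\cH(k):\cB(k)]$. This proves \case{b}. We have also shown that all but $O(\lambda^{d-1})$ points of $V\cap G$ lie in $G_0$.

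For \case{c}, put $\delta=\deg(\Phi|_V)$ and $Y=[m]^{-1}V$. The variety $Y$ is irreducible and is stable under $\Phi$ and $A[m]$. Since $\Phi$ commutes with $[m]$, we have $\deg(\Phi|_Y)=\delta$. For $c\in A[m]$, apply Theorem~\ref{th:HLW} to the bounded correspondence $\{(y,y')\mid y\in Y,\ (y+c,y')\in\cB\}$. Both its projections are purely inseparable, so $aq^d=\delta$. Thus
\[
\sharp\,\{y\in Y\mid\Phi(y)=y+c\}=\delta+O(\lambda^{d-1/2}).
\]
The map $my\mapsto\Phi(y)-y$ is an isomorphism from $A^\Phi/mA^\Phi$ onto $A[m]/(\Phi-1)A[m]$. Multiplication by $m$ sends the set just counted onto the intersection of $V$ with the coset of $mA^\Phi$ corresponding to $c$. Its fibres have cardinality $\sharp\,(A[m]\cap A^\Phi)=[A^\Phi:mA^\Phi]$. So each coset of $mA^\Phi$ in $A^\Phi$ contains $\delta/[A^\Phi:mA^\Phi]+O(\lambda^{d-1/2})$ points of $V$. Summing over the cosets contained in $G_0$ gives \case{c}.
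\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bound}]
Here all constants depend only on $g$ and $D$. By Proposition~\ref{prop:weak} we may suppose that $\lambda$ is large, and we may suppose that $\sharp\,(V\cap G)\geq\lambda^d$. Apply Theorem~\ref{th:structure} with $\ve=1$, and put $j=[A^\Phi:G_0]$.

By \case{a}, the eigenvalues $\omega$ of $\Phi$ with $|\omega|^2>\lambda$ are exactly the eigenvalues of $\Phi$ on some $\Phi$-stable abelian subvariety $B$. Taking products over these eigenvalues, and using that $\Phi-1$ is separable, we have
\[
\prod|\omega-1|=\sharp\,(B\cap A^\Phi)\leq j\,\sharp\,(B\cap G)\leq j\lambda^{\dim B}.
\]
Hence $\prod(|\omega|/\sqrt\lambda)\leq j\,(1+O(\lambda^{-1/2}))$. The homology class of $V$ is an eigenvector of $\Phi$ with eigenvalue $\deg(\Phi|_V)$. So $\deg(\Phi|_V)$ is a product of $2d$ of the $2g$ eigenvalues of $\Phi$, and
\[
\deg(\Phi|_V)\leq\lambda^d\prod\big(|\omega|/\sqrt\lambda\big)\leq j\lambda^d\big(1+O(\lambda^{-1/2})\big).
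\]
We conclude by \case{c}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torsion}]
\case{a} Return to a sequence, with $G=A[N]$, $\lambda=N^2$ and $\ve=\kappa$. The separable isogeny $1-\Phi$ has kernel contained in $A[mN]$, so $mN=v(1-\Phi)$ for some isogeny $v$. Since $(1-\Phi)^*L\asymp N^2L$, the isogeny $v$ is bounded. Put $\eta=v\pi_1\pi_2^{-1}$, a bounded quasi-isogeny, so that $v-mN=\eta F_q$. Denote by $\dagger$ the adjoint with respect to $L$ and $L^{(q)}$. Then
\[
m^2N^2-mN(v+v^\dagger)+vv^\dagger=q\,\eta\eta^\dagger.
\]
Take trace-free parts in $\End(A)\otimes\bQ$, with the norm given by the Rosati form. The trace-free part of a bounded element is either zero or of norm $\asymp1$. As $q\asymp N^2$, those of $\eta\eta^\dagger$, $v+v^\dagger$ and $vv^\dagger$ must vanish in turn.

Put $u=mv^{-1}$, so that $\Phi=1-Nu$. Then $t=u+u^\dagger$ and $n=uu^\dagger$ are fixed rational numbers, and $\Phi^\dagger\Phi=Q=nN^2-tN+1$. It follows that $\deg(\Phi|_V)=Q^d$ and $\sharp\,A^\Phi=(nN^2)^g$. Also $Q$ is a power of $p$, since $\deg\Phi=Q^g$ is.

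The numbers $j=[A^\Phi:G_0]$ and $j'=N^{2g}/\sharp\,G_0$ are integers with $n^g=j/j'$. By Theorem~\ref{th:structure}~\case{c},
\[
\kappa\leq\frac{\sharp\,(V\cap A[N])}{N^{2d}}=j^{-(g-d)/g}\,j'^{\,-d/g}+O(1/N).
\]
Since $\kappa>2^{-1/g}$, we get $j=j'=n=1$. So $1-\Phi$ and $[N]$ are separable with the same kernel, and $u$ is an automorphism. Then $t=u+u^{-1}$ is an integer, and $4-t^2=(u-u^\dagger)(u-u^\dagger)^\dagger\geq0$. As $\Phi$ fixes $A[N]$, it also preserves the original, untranslated $V$.

\case{b} For large $N$ we have $\kappa N^{2d}\leq(N-1)^{2d}$, so we may suppose that \case{a} applies. Then $V\cap A[N]$ is the set of fixed points of $\Phi$ on $V$. They are simple, so their number is given by the Lefschetz formula.

By Theorem~\ref{th:PR}, there is an isogeny $h:A_0\to A$ under which some $\Phi^s$ corresponds to the Frobenius endomorphism of a model of $A_0$ over $\bF_{Q^s}$. The variety $h^{-1}(V)$ is stable under this endomorphism, so it is defined over $\bF_{Q^s}$. The cohomology of $V$ injects into that of $h^{-1}(V)$. By Deligne's theorem \cite{De80}, the eigenvalues of $\Phi$ on $H^i(V)$ have modulus at most $Q^{i/2}$. If $t=2$, then $Q=(N-1)^2$ and we are done.

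Suppose $t<2$. The space $H^1(A)$ injects into $H^1(V)$. By Poincar\'e duality, $2g$ of the eigenvalues on $H^{2d-1}(V)$ therefore have sum $Q^{d-1}g(2-tN)$. The Betti numbers of $V$ are bounded, so
\[
\sharp\,(V\cap A[N])\leq N^{2d}+\big((g-d)t+b_1(V)-2g\big)N^{2d-1}+O(N^{2d-2}).
\]
The asserted bound is $N^{2d}+(b_1(V)-2d)N^{2d-1}+O(N^{2d-2})$. Its second coefficient is larger by $(g-d)(2-t)>0$, and the result follows for large $N$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{ex}\label{ex:prim}
Let $X$ be a curve of genus $g\geq2$ in its jacobian $J$, and let $W_d$ be the sum of $d$ copies of $X$, with $0<d<g$. A point stabilizing $W_d$ stabilizes $W_{g-1}$, so it is zero. The curve $[m]^{-1}X$ is irreducible, and its $d$-th power maps onto $[m]^{-1}W_d$. Hence $W_d$ is primitive. For $d=1$, Theorem~\ref{th:bound} gives $\sharp\,(X\cap J[N])\leq N^2+O_g(N)$ for every curve, base point and characteristic, including the range $2\leq p\leq N$.

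An irreducible theta divisor $\Theta$ also has trivial stabilizer. Suppose its inverse image under an isogeny had $e>1$ components. Then there would be an \'etale isogeny of degree $e$ pulling $\Theta$ back to a sum of $e$ translates of a divisor $E$. Euler characteristics give $e=e^g\chi(E)$, which is impossible. So $\Theta$ is primitive. So is every smooth ample divisor with trivial stabilizer, since its \'etale inverse images are smooth and connected.
\end{ex}

\begin{ex}\label{ex:max}
Suppose that $X$ is maximal over $\bF_{r^2}$, with a rational base point, and put $N=r+1$. The curves $y^2+y=x^\ell$ of \cite{Bo20} have this property for infinitely many $r$. Frobenius acts on $J$ as $1-N$, so $J[N]=J(\bF_{r^2})$. Counting points on the $d$-th symmetric power of $X$ gives
\[
\sharp\,(W_d\cap J[N])=N^{2d}+2(g-d)N^{2d-1}+O_g(N^{2d-2}).
\]
Thus neither the leading coefficient nor the order of the error term in Theorem~\ref{th:bound} can be improved. If $d$ is less than the gonality of $X$, then $W_d$ is isomorphic to the symmetric power and equality holds in Theorem~\ref{th:torsion}~\case{b}.
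\end{ex}

\begin{ex}
Keep $X$ and $r$ as above, with $r$ odd. The curve $[2]X$ has trivial stabilizer, and it contains about $4N^2$ points of $J[N]$ when $N=(r+1)/2$. The curve $[2]^{-1}X$ has irreducible inverse images, and it contains about $4^{g-1}N^2$ points of $J[N]$ when $N=2(r+1)$. So both conditions in the definition of primitivity are needed.
\end{ex}

\begin{ex}
The extremal cases are not all supersingular. Let $p=N^2+1$ be prime, with $4\mid N$, and let $A=E^g$, where $E$ is the ordinary curve $y^2=x^3-x$ over $\bF_p$. Frobenius acts as $1\pm N\sqrt{-1}$, so $A[N]=A(\bF_p)$. Any primitive $V$ of bounded degree defined over $\bF_p$ contains $N^{2d}+O(N^{2d-1})$ points of $A[N]$. This is the case $t=0$ of Theorem~\ref{th:torsion}.
\end{ex}

\section{Appendix: proofs of Proposition~\ref{prop:weak} and Lemma~\ref{lem:sesh}}

The argument is of the kind used in the zero estimates of Philippon \cite{Ph86} and in Nakamaye's work on Seshadri constants \cite{Na96}. We first show that every irreducible curve $X\subseteq A$ satisfies
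\begin{equation}\label{eq:curve}
\mu:=\sum_{\gamma\in G}\mult_\gamma X\leq g\lambda\deg X.
\end{equation}
We may suppose that $0\in X$. Let $B$ be the abelian subvariety generated by $X$, of dimension $h$. Let $0<c<1/\lambda$. Since $\sharp\,(G\cap B)\leq\lambda^h$, for large $n$ there is a non-zero section $f$ of $L^n|_B$ of order at least $cn$ at every point of $G\cap B$. Let $T_j$ be the sum of $G\cap B$ and $j$ copies of $X$, and let $r_j$ be the least order of $f$ at a point of $T_j$.

Take $y\in T_j$, and let $r$ be the generic order of $f$ along $y+X$. Some invariant Hasse--Schmidt derivative of $f$ of order $r$ defines a non-zero section of $L^n$ on $y+X$. At the points $y+\gamma$, $\gamma\in G\cap X$, it vanishes to order at least $r_j-r$. So $(r_j-r)\mu\leq n\deg X$, and therefore $r_{j+1}\geq r_j-n\deg(X)/\mu$. Since $T_h=B$, we have $r_h=0$. Hence $c\mu\leq h\deg X$, which proves \eqref{eq:curve}.

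By \eqref{eq:curve}, the class $g\lambda L-E$ is nef on the blow-up of $A$ along $G$, where $E$ is the exceptional divisor. By Kleiman's theorem, its top self-intersection on the strict transform of $V$ is non-negative. This says that $\sum_\gamma\mult_\gamma V\leq(g\lambda)^d\deg V$, and Proposition~\ref{prop:weak} follows.

Projecting a curve to a factor on which it is not constant shows that \eqref{eq:curve} holds for $G^r\subseteq A^r$. It also shows that $gH-E$ is nef on the blow-up of $A\times A$ along any $G$-orbit of points. Parts \case{a} and \case{b} of Lemma~\ref{lem:sesh} follow as before.

For \case{c} we may suppose that the coset is $G$, replacing $L$ by a translate. Put $M=L^b$, so that $M-(r+g+1)E$ is ample. When $p=0$, the assertion follows from Kodaira vanishing on the blow-up. When $p>0$, we argue as Musta\c t\u a and Schwede \cite{MS14}. Let $\fm$ be the ideal of $G$. By Serre vanishing, for a large power $q$ of $p$ the sections of $M^q$ surject onto $M^q/\fm^{(r+g+1)q}M^q$. Moreover $\fm^{(r+g+1)q}\subseteq(\fm^{r+1})^{[q]}$. The canonical bundle of $A$ is trivial, so the trace of the absolute Frobenius $F$ of exponent $q$ gives a surjection of sheaves $F_*(M^q)\to M$. It sends $(\fm^{r+1})^{[q]}M^q$ into $\fm^{r+1}M$. Hence the sections of $M$ surject onto $M/\fm^{r+1}M$. \qed

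\end{document}
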